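\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\iv}{^{-1}}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ta}{\mathsf a}
\newcommand{\tb}{\mathsf b}
\newcommand{\tY}{\widetilde Y}

\begin{document}

\title{A finitely presented Tarski monster of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large prime $p$ there exists an infinite finitely presented group in which every proper non-trivial subgroup has order $p$. This group is simple, has exponent $p$, and satisfies both the maximal and the minimal condition for subgroups. The proof combines graded small cancelation with a Higman-type construction which uses neither commutativity relations nor HNN-extensions.
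\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove the following statement (see Theorem \ref{th:1}).

\begin{theorem}\label{main}
For every sufficiently large prime $p$ there exists an infinite finitely presented group all of whose proper non-trivial subgroups have order $p$.
\end{theorem}

The presentation is finite in the class of all groups, so the law $x^p=1$ is itself a consequence of finitely many relations. Infinite groups with this subgroup structure, the \emph{Tarski monsters}, were constructed by Olshanskii \cite{Ol82,Olbook} by means of infinite presentations. The question whether a Tarski monster can be finitely presented appears in \cite{OS} and in \cite[Problem 1.3]{Sa}. Theorem \ref{main} answers it for monsters in the classical sense, those of prime exponent.

The group in Theorem \ref{main} is simple and is generated by any two non-commuting elements. Being finitely presented and simple, it has solvable word problem and is isolated in the space of marked groups. It is a finitely presented solution of Schmidt's problem (a non-abelian infinite group whose proper subgroups are finite), and a finitely presented group with the minimal condition which is not virtually abelian. It also gives a closed smooth $4$-manifold with infinite fundamental group, all of whose non-trivial connected covers have fundamental group of order $1$ or $p$.

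The closest earlier results are these. Olshanskii and Sapir \cite{OS} constructed a finitely presented ascending HNN-extension of an infinite group of finite exponent. Olshanskii \cite{Ol19} proved Higman's embedding theorem \cite{Hi} inside Burnside varieties of large odd exponent, where the law is given for free. An infinite finitely presented periodic group was recently found by OpenAI \cite{OAI}. It is a Steinberg group, so it has infinite abelian subgroups, and no bound on its exponent is asserted.

There are two obstacles to Theorem \ref{main}. Olshanskii's monsters are direct limits of infinite hyperbolic groups, and a finitely presented torsion group is never such a limit. So the relations have to be produced by some kind of machine. This is the idea of Rips recorded in \cite{OS,Sa}. But the usual machines rely on commuting subgroups, and these would collapse in a Tarski monster. We use a different machine, with three ingredients.

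\begin{itemize}
\item A relation to be derived is written along one side of a large grid whose other edges carry new letters. This reduces it to relations of bounded length, the \emph{tiles}, in an infinite alphabet.
\item A large family of tiles is placed on the chambers of a finite quotient of a hyperbolic building. Every face is shared by many chambers, so the family follows from a smaller family of relations. These are cut into tiles again. After finitely many steps we arrive at a fixed finite set.
\item The infinite alphabet is kept in the geometric part of the proof. In every relation of the machine we regard the ``old'' letters as an error term. The remaining letters satisfy a small cancelation condition, and the error is small enough for Burnside and Tarski relations to be imposed on top.
\end{itemize}

Several ideas are borrowed. Contiguity subdiagrams, weights, periods and the shape of the Tarski relations are Olshanskii's \cite{Olbook}. Lemma \ref{l:green} and Proposition \ref{p:rigid}(a) are modeled on \S16 and \S18 of that book. His statements cannot be quoted, because our cells have error terms and because the relations of the machine already imply the relations of all ranks. So we give complete proofs, and use a numerical cost in place of the rank. Relators read on labeled graphs come from graphical small cancelation; see \cite{Gr}, and \cite{CG} for its use over Burnside groups. A system of tiles which simulates itself is an idea of Durand, Romashchenko and Shen \cite{DRS}. It is also used, for algebras, in \cite{OAI}.

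We make no attempt to estimate $p$. The method says nothing about finitely presented groups of intermediate growth, and it leaves open the following.

\begin{prob}
Is there a Tarski monster of prime exponent which has type $F_\infty$?
\end{prob}

\section{Preliminaries}

\subsection{Parameters and diagrams}

We use positive parameters
$$\beta,\ \alpha,\ \gamma,\ \e,\ \zeta,\ s\iv,\ M\iv,\ J\iv,\ K\iv,\ h\iv,\ p\iv .$$
Here $\beta=10^{-12}$, and each parameter is sufficiently small in terms of the preceding ones. The numbers $s,M,J,K,h$ are integers and $p$ is a prime. Put $n=\lfloor p/1000\rfloor$.

Every letter will have a positive integer \emph{length}. Let $\R$ be the wedge of circles, one for each letter, where each circle is subdivided into as many edges as the length of its letter. Words are closed edge paths in $\R$, and $|q|$ is the number of edges of a path $q$.

We draw van Kampen diagrams in the dual form, as pictures. Thus a \emph{diagram} is a disc containing finitely many disjoint discs, the \emph{cells}, and disjoint curves, the \emph{tracks}. A track is closed or has its ends on cells or on the boundary. Tracks are transversally oriented and labeled by edges of $\R$, and the regions between them are labeled compatibly by vertices.

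A \emph{path} in a diagram avoids the interiors of cells and is transverse to the tracks. Its crossings with tracks are its \emph{edges}, and its other points are \emph{vertices}. So it has a label, which is a path in $\R$, and a length. We often denote a path and its label by the same symbol. The boundary label of a cell $\pi$ is a relator or its inverse, and $|\pi|$ is its length. A \emph{subdiagram} is a disc bounded by a simple closed path. A \emph{section} is a subpath of the boundary. A section of $\Delta$ is \emph{straight} if the length of each of its subpaths is at most $1+\beta$ times the distance in $\Delta$ between the endpoints.

Our relators are of two kinds, \emph{long} and \emph{marked}. In a marked relator every occurrence of a letter is declared either \emph{marked} or \emph{rough}.

\begin{df}
Let $q$ be a section, or the boundary of a cell $\Pi$. A \emph{contiguity subdiagram} of a cell $\pi\ne\Pi$ to $q$ is a subdiagram containing neither $\pi$ nor $\Pi$, with boundary $t_1at_2b$, where $a\subset\partial\pi$, $b\subset q$, and $|t_1|,|t_2|\le\zeta|\pi|$. If $\pi$ is marked, we require in addition that $|t_1|=|t_2|=0$ and that all but at most $\gamma|\pi|$ edges of $a$ are joined to $b$ by tracks. The \emph{degree} is $|a|/|\pi|$.
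\end{df}

\begin{df}
A diagram is \emph{tame} if the following conditions hold.
\begin{enumerate}[(T1)]
\item The boundary of every cell is a word of length at least $s$. The marked letters of a marked cell $\pi$ are pairwise distinct, and the lengths $l_i$ of its rough letters satisfy $\sum\sqrt{l_i}\le\e\sqrt{|\pi|}$.
\item At most $\e\min(|\pi|,|\pi'|)$ tracks join marked edges of two marked cells $\pi,\pi'$.
\item The boundary of a long cell $\Pi$ involves at most $\e\zeta|\Pi|/20$ different edges of $\R$.
\item An arc of a long cell is straight as a section of any subdiagram not containing that cell.
\item If a long cell $\pi$ has a contiguity subdiagram of degree $\ge\e$ to a long cell $\Pi$, then $|\pi|\le\zeta|\Pi|/9$.
\end{enumerate}
\end{df}

By (T1) a marked cell $\pi$ has at most $\e^2|\pi|$ rough edges. So by (T3) the conclusion of (T5) also holds if $\pi$ is marked and is joined to $\Pi$ by at least $\e|\pi|$ tracks. For every contiguity subdiagram in a tame diagram we have
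\begin{equation}\label{e:ab}
|b|\ge|a|-2\beta|\pi| .
\end{equation}
The ends of $b$ are joined by a path of length at most $|\pi|-|a|+2\zeta|\pi|$. Hence \emph{the degree of contiguity to a straight section is at most $0.51$.}

\subsection{A Greendlinger lemma}

\begin{lemma}\label{l:green}
Let $\Delta$ be a tame diagram with at least one cell, whose boundary is divided into at most six sections. Then some cell has disjoint contiguity subdiagrams to the sections, at most one to each, whose degrees add up to at least $1-\gamma$.
\end{lemma}

\begin{proof}
Give a cell $\pi$ the weight $\sqrt{|\pi|}$, spread evenly over its edges. Cells and sections are called \emph{nodes}. Sections count as larger than all cells.

A \emph{beam} is a quadrilateral with two opposite sides (its \emph{arcs}) on distinct nodes, at least one of which is a cell, and with interior disjoint from these nodes. Its other two sides (its \emph{ends}) cross no tracks, but they may pass through cells. We require that the weights of the cells met by an end, counted once for each passage, add up to at most $\sqrt\zeta$ times the weight of the smaller node $\pi$. If a node is a marked cell, the beam must be a thin neighborhood of one track. By an ambient isotopy the ends can be pushed off the cells they meet. They then become paths of length at most $\zeta|\pi|$.

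Consider families of disjoint beams which contain every track that joins a cell to another node. Neighborhoods of these tracks form such a family. Choose a family with the least number of beams. A cell is \emph{ordinary} if its interior misses the beams, \emph{special} if an end passes through it, and \emph{visible} in either case. The nodes of beams are visible, and a largest visible cell is ordinary. Let $W>0$ be the total weight of the ordinary cells.

\emph{Special cells.} Let $W'$ be the total weight of all passages of ends through cells. Let $S$ be the sum of the weights of the smaller nodes, over all beams without marked nodes. Then $W'\le2\sqrt\zeta S$. The part of the boundary of a special cell lying outside the beams which pass through it consists of as many intervals as there are passages. Take these intervals, the ordinary cells and the sections as vertices of a planar graph, and the beams counted in $S$ as its edges.

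At most three edges join the same two vertices. Indeed, four such beams cut the sphere into four regions, one of which contains neither of the two node cells nor the outside of $\Delta$. This region and its two adjacent beams would form a single beam. In a simple planar graph with weighted vertices, the sum over the edges of the smaller weight is at most three times the total weight. Hence $S\le(9+18)(W+W')$. It follows that $W'\le W$ and $S\le54W$. The visible cells have total weight at most $2W$.

\emph{Leaning cells.} Say that an ordinary cell $\pi$ \emph{leans} on a long cell $\Pi$ if either $\pi$ is long and a beam between them has an arc of length $\ge\e|\pi|$ on $\pi$, or $\pi$ is marked and at least $\e|\pi|$ tracks join them. Then $|\pi|\le\zeta|\Pi|/9$. Such a cell leans on no other cell and has no beam to a section. Otherwise we could join two of its beams through $\pi$ into one beam. The beams between $\pi$ and $\Pi$ all lie between the two outermost ones, so by (T4) they occupy at most $0.51|\pi|$ edges of $\pi$. Call these edges \emph{leaning}.

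Call an edge of an ordinary cell \emph{outer} if it lies on a beam to a section, and \emph{minor} if it is neither outer nor leaning. We estimate the weight of the minor edges.

(i) Take a beam between long cells $\pi,\Pi$ with $|\pi|\le|\Pi|$. If its arc on $\pi$ is shorter than $\e|\pi|$, then by (T4) both arcs are shorter than $2\e|\pi|$. Otherwise the arc on $\pi$ has no minor edges. The arc on $\Pi$ then has length at most $2|\pi|$, and weight at most $\sqrt{\zeta|\pi|}$ by (T5). These beams contribute at most $4\e S$ in total.

(ii) A track from a letter of length $l$ can end only on a cell of perimeter at least $l$. By (T1), tracks with a rough end on a visible cell contribute at most $4\e W$.

(iii) The remaining minor edges belong to tracks joining a marked edge of a visible cell to another visible cell. Fix such a pair of cells, and let $\pi$ be the smaller one. By (T2) and (T3), either there are at most $\e|\pi|$ of these tracks, or $\pi$ is marked, the other cell is at least $9/\zeta$ times larger, and the edges on $\pi$ are not minor. In both cases the pair contributes at most $2\e\sqrt{|\pi|}$. By planarity the total is at most $12\e W$.

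So the minor edges weigh at most $300\e W$. The edges of a leaning cell are leaning or minor, so the leaning edges weigh at most $330\e W$. Hence some ordinary cell $\pi$ has at least $(1-\gamma)|\pi|$ outer edges. For each section take the quadrilateral bounded by the outermost ends of the beams from $\pi$ to that section, and push its ends off the cells.
\end{proof}

We call such a cell $\pi$ a \emph{Greendlinger cell}, and say that it \emph{touches} the sections to which it has the chosen contiguity subdiagrams. Two consecutive arcs $b$ on $\partial\Delta$ are joined by a \emph{gap}, which consists of two paths $t_i$ and an arc of $\partial\pi$. The total length of the gaps is at most $2\gamma|\pi|$.

\subsection{Consequences}

All diagrams in this subsection are tame.

\begin{lemma}\label{l:area}
A diagram of perimeter $P$ has at most $9^P$ cells, and each has perimeter at most $2P$.
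\end{lemma}

\begin{proof}
Divide the boundary into four nearly equal sections and take a Greendlinger cell $\pi$. By \eqref{e:ab}, $s\le|\pi|\le1.01P$. Each contiguity subdiagram has perimeter at most $0.6P$. The rest of the diagram consists of at most four discs, each of perimeter less than $P$. Use induction on $P$.
\end{proof}

\begin{lemma}\label{l:straight}
Let $0\le\kappa\le\beta/2$ and let $q$ be a section with reduced label. Suppose that in every contiguity subdiagram of degree $\ge0.4$ to $q$, the length of $b$ is at most $1+\kappa$ times the distance between its ends. Then every subpath of $q$ has this property with $1+\kappa+20\gamma$ in place of $1+\kappa$.
\end{lemma}

\begin{proof}
Consider the subdiagram bounded by a subpath of $q$ and a geodesic $t$, and use induction on its number of cells. The case of no cells is clear. A Greendlinger cell $\pi$ has degree at most $0.51$ to $t$, so at least $0.48$ to $q$. By the assumption its degree to $q$ is at most $0.52$. So its arc $t_0$ on $t$ has length at least $0.4|\pi|$. Apply the assumption to its arc on $q$, and the inductive hypothesis to the two corners cut off by the gaps. The gaps cause a loss of at most $5\gamma|\pi|$, and the arc $t_0$ gives a gain of $20\gamma|t_0|\ge8\gamma|\pi|$.
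\end{proof}

\begin{lemma}[Cutting a corner]\label{l:cut}
Let $q,t,q'$ be consecutive sections with $q,q'$ straight, and let $\pi$ be a Greendlinger cell touching no other section. Then there is a subdiagram not containing $\pi$ whose boundary is obtained by replacing $qtq'$ with $q_1t_1q_1'$, where $q_1\subset q$, $q_1'\subset q'$, and one of the following holds.
\begin{enumerate}[(a)]
\item The degree of $\pi$ to $t$ is at least $0.01$, and $|q|-|q_1|$ and $|q'|-|q_1'|$ are at most $200(|t|-|t_1|)$.
\item The degrees of $\pi$ to $q$ and $q'$ are at least $0.4$, and $|t_1|\le2\gamma|\pi|$.
\end{enumerate}
Moreover (a) holds whenever the degree to $t$ is at least $0.01$.
\end{lemma}

\begin{proof}
Cut along the gap facing the other sections. If the degree to $t$ is less than $0.01$, we get (b). Otherwise let $l\ge0.009|\pi|$ be the length of the removed part of $t$. Then $|t|-|t_1|\ge0.9l$. The ends of the removed part of $q$, and those of $q'$, are at distance at most $l+1.01|\pi|\le114l$.
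\end{proof}

\begin{lemma}\label{l:thin}
Let $\partial\Delta=t_1qt_2q'$ with $q,q'$ straight. Suppose that every cell having contiguity degree $\ge0.4$ to both $q$ and $q'$ has perimeter at most $r$. Let a vertex $o$ divide $q$ into parts of lengths greater than $200|t_1|$ and $200|t_2|$. Then a path of length at most $0.02r$ joins $q'$ to a vertex lying within $5r$ of $o$ along $q$. In particular $\dist(o,q')\le6r$.
\end{lemma}

\begin{proof}
Use induction on the number of cells. If there are none, the track of an edge of $q$ at $o$ must end on $q'$. Otherwise take a Greendlinger cell $\pi$. Suppose its degree to $t_1$, say, is at least $0.01$. If $\pi$ touched $t_2$, we would have $|q|\le(1+\beta)(114|t_1|+|t_2|)$, which is false. So Lemma \ref{l:cut}(a) gives a smaller diagram satisfying the hypothesis.

If both degrees to $t_1,t_2$ are less than $0.01$, then $|\pi|\le r$. On each side of $\pi$ a path of length at most $0.02r$ joins $q$ to $q'$. Either one of these two paths is as required, or it cuts off a smaller diagram satisfying the hypothesis.
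\end{proof}

\section{An auxiliary group}\label{s:aux}

Let $R\ge7$. Let $\Omega$ be the graph with \emph{outer} vertices $o_i$, \emph{inner} vertices $n_i$ and $c$ ($i\in\mathbb Z/R$), and edges
$$o_io_{i+1},\quad o_in_i,\quad o_in_{i+1},\quad n_in_{i+1},\quad n_ic .$$
It triangulates a disc and has no induced $4$-cycles. The outer neighbors of an inner vertex form a clique. Let $B$ be the dual cell decomposition of the disc, the \emph{chamber}. Its faces are the vertices of $\Omega$. Its boundary has $R$ edges, one on each face $o_i$.

Let $G$ be the graph product over $\Omega$ of cyclic groups $H_f$ of order $\mu\ge2$. For a vertex or an edge $d$ of $B$, let $H_d$ be the product of the groups $H_f$ over the faces $f$ containing $d$. Let $\tY$ be the graph whose vertices and edges are the pairs $(d,gH_d)$, $g\in G$. It is a union of copies of the $1$-skeleton of $B$, one for each $g$. The edges coming from $\partial B$ form the \emph{rim} of $\tY$, and the other edges are \emph{inner}. In this section lengths are numbers of edges. It is essential that the constants below do not depend on $\mu$.

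\begin{lemma}\label{l:Y}
There is a constant $C$, depending only on $R$, such that the following hold.
\begin{enumerate}[(a)]
\item A closed path of length $x\ge20$ in $\tY$ has two vertices at distance at most $C\log x$ which divide it into parts of length at least $x/5$.
\item Suppose that a path with $k\ge1$ inner edges has its ends in a component $Q$ of the rim, and has no edge in $Q$. Then its ends are joined in $Q$ by a path of length at most $Ck$.
\item A closed path of length $x$ in the rim is a product of at most $x$ conjugates of boundaries of chambers.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The right-angled Coxeter group of $\Omega$ is hyperbolic by Moussong's theorem. So the building of $G$ has a CAT$(-1)$ realization whose chamber depends only on $\Omega$ \cite[Sections 12.6, 18.3]{Davis}. Hence $\tY$ is $\delta$-hyperbolic with $\delta=\delta(R)$. Divide the path into four nearly equal arcs. The geodesic quadrilateral with the same vertices has two opposite sides at distance $O(\delta)$. Each side lies within $\delta\log_2x+1$ of its arc \cite[III.H.1.6]{BH}.

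(b) Let $P$ be the subgroup generated by the outer groups $H_f$. The components of the rim correspond to the cosets $gP$, and we may assume that $Q$ corresponds to $P$. By the normal form theorem for graph products \cite{Green}, every $g$ is uniquely a product $\mathrm{pr}(g)g'$, where $\mathrm{pr}(g)\in P$ and no reduced expression of $g'$ starts with an outer syllable. For $y\in H_f$ we have $\mathrm{pr}(gy)=\mathrm{pr}(g)$, unless $f$ is outer and adjacent to all vertices involved in $g'$. In that case $\mathrm{pr}(gy)=\mathrm{pr}(g)y$.

All elements of a coset $gP\ne P$ involve a common inner vertex. Its outer neighbors form a clique, so $\mathrm{pr}$ varies by at most two syllables on this coset. Thus $\mathrm{pr}$ changes by $O(k)$ syllables along our path. Each syllable is realized by at most $R$ edges of $Q$.

(c) A component of the rim, with its chamber boundaries filled in, is the development of the polygon of groups defining $P$. It is simply connected \cite[II.12]{BH}. Two distinct polygons do not share two consecutive edges, so the condition $C'(\frac16)$ holds. Apply Dehn's algorithm \cite{LS}.
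\end{proof}

We shall use only the values $R\le4s(s+1)$. For a constant $0<\e_1\le\frac12$ put
$$\psi(x)=x-\e_1\sqrt x .$$
On non-negative integers this function is increasing and superadditive. Define the \emph{price} of a closed path of length $x$ to be $x/4$ if it lies in the rim, and $\psi(x)$ otherwise. A closed path is \emph{irreducible} if it is not a product of conjugates of closed paths of smaller total price.

\begin{lemma}\label{l:irred}
There are $\e_1$ and $L$, independent of $\mu$, such that an irreducible path of length $x$ with $k\ge1$ inner edges satisfies $\e_1\sqrt x\le\e k$ and $x\le L$.
\end{lemma}

\begin{proof}
Suppose that the path has $y$ edges in a component $Q$ of the rim. Close up each excursion outside $Q$ using Lemma \ref{l:Y}(b). This splits the path into a closed path in $Q$ of length at most $y+Ck$, and closed paths of total length at most $x-y+Ck$. Irreducibility gives $y\le2Ck+2\sqrt x$. The path has edges in at most $k$ components. So $x\le k+2Ck^2+2k\sqrt x$, and $\sqrt x\le C'k$ with $C'$ independent of $\e_1$ and $\mu$. Take $\e_1=\e/C'$.

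Cutting along the chord from Lemma \ref{l:Y}(a) gives two paths of total price at most $x+2C\log x-1.3\e_1\sqrt x$. This is less than $\psi(x)$ for large $x$.
\end{proof}

Fix an integer $N\ge s+(L/\e)^2$.

\section{The main construction}

Let $F_0$ be a field whose order is a power of $2$ in $[2s,4s)$, and let $X=\{1,\dots,s\}\times F_0$. This will be the generating set of our group. The construction depends effectively on the index $e$ of a partial recursive function $\varphi_e$ from words over $X^{\pm1}$ to integers. We choose $e$ in Section \ref{ss:group}.

\subsection{Letters and tiles}

We shall define a finite alphabet $\Sigma$, a deterministic finite automaton over $\Sigma$, a finite group $V$, and a finite set of \emph{letter types}. For a state $\varsigma$ of the automaton, $L(\varsigma)$ is the language accepted from $\varsigma$. One state accepts all words.

A \emph{string of level $k$} is an element $(v_1,v_2,v_3;w)$ of $V^3\times\Sigma^k$. The $v_j$ are its \emph{registers} and $w$ is its \emph{tail}. A \emph{letter of level $k$} is a pair consisting of a letter type and a string of level $k$. Its length is $2^k$.

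\begin{df}
A \emph{tile type} $\tau$ consists of a \emph{free} register $r\in\{1,2,3\}$, a set $D_\tau\subset V^2$ of values of the other two registers, a state $\varsigma_\tau$, and a cyclic list of at most $4s$ \emph{sides}. A side is either a \emph{constant} from $X^{\pm1}$, or is given by a letter type, a sign, and maps $\phi\colon D_\tau\to V^2$ and $\theta\colon\Sigma\to\Sigma$. There are at least two non-constant sides, and their letter types are distinct.

Let $v$ be a string with non-free registers in $D_\tau$ and tail in $L(\varsigma_\tau)$. The \emph{tile} $\tau(v)$ is the word read along the sides. The string of a non-constant side is obtained from $v$ by applying $\phi$ to the non-free registers and $\theta$ to every symbol of the tail.
\end{df}

A tile type is \emph{simple} if $D_\tau$ and all maps $\phi$ read and change only one register $r'\ne r$. In Section \ref{ss:compress} we define $24$ partial maps, each involving two registers, called \emph{double operations}. A tile type is \emph{double} if, for some double operation $\nu$, the set $D_\tau$ is the domain of $\nu$ and each $\phi$ is either $\nu$ or the identity. Every tile type will be simple or double.

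\subsection{Sheets and the output}

Let $\T$ be a finite tree with one or two \emph{terminal} vertices, and let $H\ge2$ be such that every vertex is within distance $H$ of a terminal. In the square complex $\T\times[0,H]$, collapse $\T\times\{H\}$ and the segments over the terminals to one point. The $1$-skeleton of the result is a \emph{sheet}. The image of $\T\times\{0\}$ is its \emph{rim}, and the other edges are \emph{inner}. The rim is isometrically embedded. It contains one cycle if there are two terminals, and no cycle otherwise. That cycle is a product of conjugates of boundaries of squares.

In a \emph{sheet of level $k$} every inner edge is labeled by a word of $s$ letters of level $k$. These letters are distinct, and are not used on inner edges of other sheets. Every rim edge is labeled by the empty word or by a letter of length at most $2^k$. If there are $j$ rim edges with non-empty labels, they must be at distance at least $j$ from each other.

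Enumerate the words over $X^{\pm1}$, and let $w_k$ be the word whose number is the $2$-adic valuation of $k$. Consider the following deterministic Turing machine, confined to a tape of $k$ squares. Starting from the blank tape, it tries to compute $w_k$ and to perform $k$ steps of the computation of $\varphi_e(w_k)$. If there is enough room and it finds that $\varphi_e(w_k)\le k$, it emits $w_k$ letter by letter. In any case it then halts. A configuration without a successor is regarded as its own successor.

Choose an integer $c_0$ so that $S=2^{c_0k}$ is at least twice the number of configurations for every $k\ge1$. Consider the graph with vertices $(C,t)$, where $C$ is a configuration and $0\le t\le S^3$. For $t<S^3$ join $(C,t)$ to $(C',t+1)$, where $C'$ is the successor of $C$ if $S^2$ divides $t+1$, and $C'=C$ otherwise. If $t\equiv S^2/2\pmod{S^2}$, label this edge by the letter emitted at $C$, if any.

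Every component is a tree. Its terminals are its vertex with $t=S^3$, and the blank configuration with $t=0$ if that lies in the component. For each component and each value of the three registers, form a sheet of level $k$ with $H=S^3$. These are the \emph{output sheets}. A rim cycle of an output sheet reads either $w_k$ or the empty word.

The letters on an inner edge are named as follows. The tail records $C$, the quotient and remainder of $t$ modulo $S^2$, and the height, on parallel tracks. The type records the direction of the edge, the parities of $t$ and of the height, and a number from $1$ to $s$. A square is described by the tail that records its four edges in parallel. A finite automaton can check a step of the machine and the changes in the counters. So for a suitable $\Sigma$ and automaton, which we now fix, the squares of the output sheets are exactly the tiles of finitely many simple tile types. These types neither read nor change the registers, and their number does not depend on $V$.

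\subsection{Lowering the level}\label{ss:compress}

We first describe the construction for a given finite set of types. It will require some further types. At the end we check that all types can be listed in advance.

\subsubsection*{The group $V$}
For a tile type $\tau$ form a cycle as follows. A constant side gives one edge. A side of letter type $\ta$ gives $s$ edges $(\ta,1),\dots,(\ta,s)$, in the direction given by its sign, and then one \emph{blank} edge. Let $B_\tau$ be the chamber with this boundary and $\Omega_\tau$ its graph. Denote the outer face on the edge $(\ta,i)$ also by $(\ta,i)$, and regard all other faces as private to $\tau$.

Because of the blank edges, each $\Omega_\tau$ is an induced subgraph of the union of all these graphs. Take the graph product of cyclic groups $H_f$ of order $\mu$ over this union. It is residually finite \cite{Green}. Let $V$ be a finite quotient in which no non-trivial element of syllable length at most $6L+3$ dies.

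Consider the tuples $[\tau,\sigma,d,vH_d]$ and $[f,\sigma,vH_f]$. Here $\sigma\in\Sigma$, $v\in V$, $d$ is an edge or a face of $B_\tau$, and $f$ has the form $(\ta,i)$. There are at most $C_1|V|/\mu$ of them, where $C_1$ depends only on $\Sigma$ and the types. Take $\mu\ge C_1$ and \emph{identify these tuples with distinct elements of $V$.}

\subsubsection*{Definitions of letters}
The numbers $1,\dots,s$ are letter types. For every letter $y=(\ta;v_1,v_2,v_3;\sigma w)$ of level $k+1$ we introduce the \emph{definition}
\begin{equation}\label{e:def}
y=y_1\cdots y_s,\qquad y_i=\bigl(i;\,[f,\sigma,v_1H_f],[f,\sigma,v_2H_f],[f,\sigma,v_3H_f];\,w\bigr),
\end{equation}
where $f=(\ta,i)$. The letters $y_i$ have level $k$. Any two of them determine $y$, since different subgroups $H_f$ intersect trivially.

Letters of level $0$ are defined in terms of $X$. Let $F_j$ be the field of order $2^j|F_0|$, with $s$ chosen points $\xi_1,\dots,\xi_s$. Let $X_j=\{1,\dots,s\}\times F_j$ be disjoint alphabets of letters of length $1$, with $X_0=X$. Since $|X_{j+1}|\le|F_j|^2$, we can assign to each $y\in X_{j+1}$ its own affine function $\lambda$ on $F_j$. The definition of $y$ is $y=\prod_i(i,\lambda(\xi_i))$. As soon as $|F_j|^2$ exceeds the number of letters of level $0$, we define those letters in this way and stop. Again any two letters on the right side determine $y$.

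\subsubsection*{The graphs $Y$}
Let $\tau(v)$ be a tile of level $k+1$ with tail $\sigma w$. By varying its free register $r$ we obtain a family of tiles indexed by $V$. With this family we associate the finite graph $Y$ whose vertices and edges are the pairs $(d,uH_d)$, with $d$ in $B_\tau$ and $u\in V$. We say that $Y$ has level $k$. Each component of $Y$ is a quotient of $\tY$, and connected subgraphs of $\tY$ with at most $2L$ edges embed in it.

Label the rim edge $((\ta,i),uH_{(\ta,i)})$ by $y_i$, where $y$ is the letter of type $\ta$ in the tile with free register $u$. By \eqref{e:def} this depends only on the coset. Constant edges keep their labels, and blank edges get the empty word. Label the inner edge $(d,uH_d)$ by $N$ letters of the types $(r,1),\dots,(r,N)$. Their string has $[\tau,\sigma,d,uH_d]$ in register $r$, the other two registers of $v$, and tail $w$. Different inner edges, in the same or in different graphs $Y$, have different letters.

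The boundary of the chamber $u$ reads the tile with free register $u$, with the definitions substituted. So \emph{the tiles of the family follow from the definitions and the boundary labels of the faces of $Y$.}

\subsubsection*{Operations}
To a face $(f,uH_f)$ of $Y$ assign the string $P$ of level $k$ which has $[\tau,\sigma,f,uH_f]$ in register $r$, the other two registers of $v$, and tail $w$. If $f=(\ta,i)$, let $\phi_f,\theta_f$ be the maps of the side $\ta$ of $\tau$. For other faces let $\phi_f$ be the identity of $D_\tau$.

We use the following partial maps on strings, called \emph{operations}. All but the first require register $r$ to contain a tuple $[\tau,\sigma,f,uH_f]$ for which they make sense.
\begin{itemize}
\item $\mathrm{Tail}(\theta,\varsigma)$ applies $\theta$ to the tail, provided the tail is in $L(\varsigma)$.
\item $\mathrm{Edge}(r,j)$ replaces register $r$ by $[\tau,\sigma,d,uH_d]$, where $d$ is the $j$th edge of $f$.
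\item $\mathrm{Last}(r)$ replaces register $r$ by $[f,\theta_f(\sigma),uH_f]$.
\item $\mathrm{Apply}(r,r')$ applies $\phi_f$ to register $r'$, provided $\tau$ is simple with registers $r,r'$.
\item $\mathrm{Forget}(r,r')$ replaces the content $v'$ of register $r'$ by $[f,\theta_f(\sigma),v'H_f]$.
\end{itemize}
The \emph{double operations} are the twelve of the last two kinds and the identity maps of their domains. We count all of them as operations. On strings $P$, the map $\phi_f$ is always realized by a double operation $\nu$. This is $\mathrm{Apply}(r,r')$ if $\tau$ is simple, and $\phi_f$ itself if $\tau$ is double.

The string of every non-constant letter on the face is obtained from $P$ by at most five operations. For an inner edge use $\mathrm{Edge}$. For a rim edge use $\mathrm{Tail}$, then $\nu$, then $\mathrm{Forget}$ twice, then $\mathrm{Last}$.

For an operation $\nu$, a letter type $\tb$ and a string $v$ in the domain of $\nu$, the \emph{expansion} is the relation
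\begin{equation}\label{e:exp}
(\tb;\nu(v))=\prod_{i=1}^s\bigl((\tb,\nu,i);v\bigr).
\end{equation}
Here $(\tb,\nu,i)$ are new letter types. We start with the types $\tb=i$ and $\tb=(r,j)$, and iterate five times. For fixed $\tb$ and $\nu$, the expansions are the tiles of one simple or double tile type.

By means of expansions, the label of the face becomes a word in constants and in letters with the single string $P$. This word $U_\kappa(P)$ depends only on $P$ and on the \emph{shape} $\kappa$ of $(\tau,\sigma,f)$, which consists of the following data:
\begin{itemize}
\item the register $r$, the name of $\nu$, and the state $\varsigma$ reached from $\varsigma_\tau$ by reading $\sigma$;
\item the number and the orientations of the edges of $f$;
\item the position of its rim edge, if any, and whether this edge is blank, is a given constant, or has a given index $i$ and map $\theta_f$.
\end{itemize}

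\subsubsection*{Boxes}
For each conceivable shape $\kappa$ take the sheet over a segment of even length $H$ whose ends are the terminals. Write $U_\kappa$ along the rim, with the letters far apart. Label the inner edges by new letter types $(\kappa,d,i)$, where $d$ is the edge and $i\le s$. Giving all letters a string $P$, we obtain a labeled sheet.

Keep its left half only if register $r$ of $P$ contains a tuple of shape $\kappa$ and the tail is in $L(\varsigma)$. Keep its right half only if $\nu$ is defined at $P$. What remains, if anything, is a sheet with one or two terminals. We call it a \emph{box}. Each square of the left half gives a simple tile type, and each square of the right half gives a double tile type. \emph{Both halves are present exactly when $P$ is the string of a face of shape $\kappa$ in some graph $Y$.} We take $H$ large in terms of $s$ and $N$.

\subsubsection*{The order of choices}
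The \emph{names} of the operations and the set of conceivable shapes depend only on $s$, $\Sigma$ and the automaton. So we can first list all letter types and all tile types (output, expansion and box), together with their sides. This determines the chambers $B_\tau$ and $C_1$. We then choose $\mu$, $V$ and the identification of tuples with elements of $V$. After that we define the operations on at most one register, the simple tile types, the double operations, and the double tile types, in this order.

\subsection{The marked relators}

Every relator is given a \emph{cost}. The marked relators are the following, where $k$ is the level of the marked letters ($k=0$ for the alphabets $X_j$).
\begin{enumerate}[(M1)]
\item The definitions and the expansions. The left side is rough and the right side is marked. The cost is $2^k$.
\item The labels of simple cycles in output sheets and boxes which contain an inner edge. A cycle with $x$ edges costs $2^kx$.
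\item For each graph $Y$, the labels of the images in $Y$ of simple cycles of $\tY$ which contain an inner edge. A cycle with $x$ edges costs $20s\,2^k\psi(x)$.
\end{enumerate}
In (M2) and (M3) the letters on inner edges are marked and those on the rim are rough. Edges with empty label are counted in $x$.

\subsection{The long relators}\label{ss:long}

Put
$$\Lambda(m)=(pm)^3,\qquad f(0)=20sL,\qquad f(m)=100^{\Lambda(m)}f(m-1).$$
The cost of a diagram is the sum of the costs of its cells. For a closed path $w$, let $\|w\|$ be the least cost of a diagram with boundary label $w$, or $\infty$ if there is none. Write $u\approx_mv$ if $\|uv\iv\|<f(m)$. The long relators introduced at step $m$ will cost $f(m)$. So the relation $\approx_m$ is defined before step $m$.

\subsubsection*{Periods}
At step $m\ge1$ we go through the finitely many cyclically reduced words of length $m$ in a fixed order. Such a word $A$ is declared a \emph{period} unless
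\begin{equation}\label{e:period}
A\approx_mT\iv B^kT,\qquad|T|\le pm,\quad|k|\le p,
\end{equation}
where $B$ is a shorter word or an earlier period of length $m$. For each period we introduce the \emph{Burnside relator} $A^p$. A path is \emph{$A$-periodic} if it is a reduced path, in either direction, on the circle of length $m$ labeled by $A$.

\subsubsection*{Bridges}
Let $A$ be a period of length $m$. A word $Z$ is \emph{admissible} for $A$ if $|Z|\le Jm$ and $Z\not\approx_mA^j$ for $|j|\le2J$. For $0\le u,u'\le10Km$, consider the subpath of $\cdots AAZAA\cdots$ which starts $u$ edges before $Z$ and ends $u'$ edges after $Z$. Consider the reduced paths $T$ with $|T|\le30Km$ which are $\approx_m$ to this subpath. Fix a triple $(u,u',T)$ minimizing
\begin{equation}\label{e:bridge}
|T|-(1-\alpha)(u+u').
\end{equation}
The path $T$ is the \emph{bridge} of $Z$.

\subsubsection*{Tarski relators}
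Choose a maximal set $\mathcal Z_A$ of admissible words such that no two of them satisfy $Z'\approx_mA^iZA^j$ with $|i|,|j|\le K^2$. Fix integers $n_{x,i}\in[n,2n]$, for $x\in X$ and $0\le i\le h$, with pairwise differences at least $K^2$. For every $Z\in\mathcal Z_A$ and every admissible $x\in X$ take the cyclic word
\begin{equation}\label{e:tarski}
xA^{n_{x,0}}\,ZA^{n_{x,1}}\,ZA^{n_{x,2}}\cdots ZA^{n_{x,h}} .
\end{equation}
Replace the subpath around each \emph{junction word} $x$ or $Z$ by its bridge. The result is a \emph{Tarski relator} with period $A$. Its $A$-periodic parts between the bridges are its \emph{blocks}. The long relators of step $m$ are the Burnside and Tarski relators with periods of length $m$.

\subsection{The group $\G$}\label{ss:group}

Only finitely many relators have cost below a given bound. For a finite set of relators, it is decidable whether a word bounds a diagram with a given number of cells. So by induction on $m$, the relations $\approx_m$ and the long relators are computable, uniformly in $e$. (We make all choices by taking the first possibility.) Let $F(e,w)$ be the cost, rounded up, of the first diagram for $w$ found in an exhaustive search. By Kleene's recursion theorem \cite{Rog} there is an $e$ with $\varphi_e(w)=F(e,w)$ for all $w$.

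\begin{df}
Fix this $e$. The group $\G$ is given by all the letters, subject to all marked and long relators.
\end{df}

\section{The main result}

Theorem \ref{main} is contained in the following statement.

\begin{theorem}\label{th:1}
(1) The group $\G$ is finitely presented.

(2) The group $\G$ is infinite and has exponent $p$.

(3) Every proper non-trivial subgroup of $\G$ has order $p$.
\end{theorem}

\subsection{The group $\G$ is finitely presented}

\begin{lemma}[Part (1) of Theorem \ref{th:1}]
Let $G_0$ be generated by the alphabets $X_j$ and the letters of level $0$, subject to the definitions of these letters and the tiles of level $0$. Then $G_0\cong\G$.
\end{lemma}

\begin{proof}
Interpret all other letters in $G_0$ by \eqref{e:def}. Every tile is trivial in $\G$, so there is an epimorphism $G_0\to\G$. Both groups are generated by $X$.

Suppose that all tiles of level $k$ are trivial in $G_0$. The boxes and expansions show that the faces of all graphs $Y$ of level $k$ have trivial labels. Hence the tiles of level $k+1$ are trivial. By induction all tiles are trivial in $G_0$.

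If a word $w$ over $X^{\pm1}$ is trivial in $\G$, then $\varphi_e(w)$ is defined. So $w$ is emitted for all large $k$ with $w_k=w$. Then $w$ is the label of the rim cycle of an output sheet, and is trivial in $G_0$.
\end{proof}

\subsection{Marked cells}

A diagram is \emph{minimal} if it has the least cost among the diagrams with its boundary label. Subdiagrams of minimal diagrams are minimal.

\begin{lemma}\label{l:marked}
The marked cells of a minimal diagram satisfy {\rm(T1)} and {\rm(T2)}. Each such cell $\pi$ costs at most $f(0)|\pi|$.
\end{lemma}

\begin{proof}
The boundary of a chamber in a graph $Y$ of level $k$ is filled by one tile of level $k+1$ and at most $4s$ definitions. This costs at most $5s\,2^k$. By Lemma \ref{l:Y}(c) and superadditivity of $\psi$, the label of any closed path in $\tY$ has a diagram of cost at most $20s\,2^k$ times its price.

The rim cycle of a sheet of level $k$ and length $H$ has a diagram of cost at most $2^kH/2$. For a box, it is filled by one face of $Y$ and boundedly many expansions, and $H$ is large. For an output sheet which reads $w_k$ we have $\|w_k\|\le\varphi_e(w_k)\le k$. So a closed path with $x$ edges in a sheet has a diagram of cost at most $2^kx$, and at most $2^kx/2$ if it lies in the rim.

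\emph{Cells of kind} (M1). Condition (T1) holds because $s$ is large. Two such cells joined by a track with marked ends either cancel, or are different definitions. In the second case they have only one marked letter in common, and (T2) holds.

\emph{Cells of kind} (M2). Suppose two such cells are joined by a track with marked ends. Then they come from the same sheet, and their union is bounded by a closed path with two edges fewer. This contradicts minimality.

Let a cell have $x_1$ inner and $x_2$ rim edges. Close up each inner arc by a geodesic in the rim. This gives a diagram of cost at most $2^k(2x_1+(x_1+x_2)/2)$, so $x_2\le3x_1$. If the cell has $j$ rough letters, their spacing gives $j^2\le4x_1$. The perimeter is at least $s2^kx_1$, and (T1) follows.

\emph{Cells of kind} (M3). The corresponding cycles are irreducible, so they have at most $L$ edges and embed in $Y$. Condition (T1) follows from the choice of $N$.

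Take two such cells, with $x$ and $x'$ edges, and suppose that $j\ge1$ of their inner edges are joined by tracks. Lift the two cycles to $\tY$ so that one of these edges is shared. Their union embeds in $Y$, so all $j$ edges are shared. By planarity these edges occur on the two cycles in opposite cyclic orders. Hence the union of the two cells along one track is bounded by a product of conjugates of closed paths of total length $x+x'-2j$. Their total price is at most
$$\psi(x+x')-j\le\psi(x)+\psi(x')+\e_1\sqrt{\min(x,x')}-j .$$
So $j\le\e_1\sqrt{\min(x,x')}$, and Lemma \ref{l:irred} gives (T2).

Cells of different kinds have no marked letters in common. The bound on the cost is clear in each case.
\end{proof}

\subsection{Long cells}

\begin{lemma}\label{l:rep}
Let $Z$ be a closed path with $|Z|\le m$. Then $\|Z\iv T\iv C^kT\|\le2f(m)$ for some $T,C,k$, where $|T|\le2pm^2$, $|k|\le p$, and $C$ is empty or a period of length at most $m$. In particular $\G$ satisfies the law $x^p=1$.
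\end{lemma}

\begin{proof}
Reduce $Z$ cyclically. If the result is neither empty nor a period, use \eqref{e:period}. If $B$ is shorter, apply the inductive hypothesis to it and reduce the exponent modulo $p$. The total cost is at most $f(m)+3pf(m-1)$.
\end{proof}

Call a tame diagram \emph{good} if it has the following further property. Let a cell $\pi$ have contiguity degree $\ge0.4$ to a long cell $\Pi$ with period of length $m$. Then $|\pi|\le3m$ if $\Pi$ is a Burnside cell, and $|\pi|\le10Km$ if $\Pi$ is a Tarski cell.

We prove by induction on the cost that all minimal diagrams are good. This is legitimate, since only finitely many costs lie below any bound.

\begin{assumption}\label{a:ind}
Until Lemma \ref{l:good}, all minimal diagrams of cost less than $c$ are good. All diagrams considered are minimal and cost less than $c$, and all periods $A$ considered satisfy $f(|A|)\le c$.
\end{assumption}

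Lemmas \ref{l:area} and \ref{l:marked} have two consequences, which we use without further reference.

First, if $f(m)\le c$, $|w|\le\Lambda(m)$ and $w\approx_m1$, then in fact $\|w\|\le10^{\Lambda(m)}f(m-1)$. So we may combine fewer than $10^{\Lambda(m)}$ relations $\approx_m$ of length at most $\Lambda(m)$, and obtain a relation $\approx_m$ again. All our calculations stay within these bounds.

Second, \emph{a closed path of length less than $pm/2$ in one of our diagrams has label $\approx_m1$.} Indeed, it splits into simple loops. The cells inside these loops have perimeter less than $pm$, so the long ones have periods shorter than $m$.

\begin{prop}\label{p:rigid}
Let $A$ be a period of length $m$. Suppose that $t_1q'\approx_mqt_2$, the total length of these paths is less than $pm/2$, and $|t_1|,|t_2|\le d$, where $m\le d\le K^2m$. Assume one of the following.
\begin{enumerate}[(a)]
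\item The paths $q,q'$ are $A$-periodic and $|q|\ge Mm+500d$.
\item The paths $q,q'$ are arcs of Tarski relators with period $A$, read in either direction, and $|q|\ge20nm$.
\end{enumerate}
Then $q,q'$ run in the same direction on the same circle, which is labeled by $A$ in case (a) and by a relator in case (b). Moreover $t_1\approx_mt$, where $t$ is a path of length at most $2d$ on this circle from the start of $q$ to the start of $q'$.
\end{prop}

We say that $A$ is \emph{rigid} if the proposition holds for $A$. It will be proved by induction along the list of periods. In Lemmas \ref{l:per}--\ref{l:conj} we assume that \emph{the periods of all cells of the diagram in question, and all earlier periods, are rigid.}

\begin{lemma}\label{l:overlap}
Let $a,b$ be straight sections of a diagram. Let $b$ be $C$-periodic for a period $C$, and let $A$ be a rigid period. Suppose every vertex of $b$ is within $d$ of $a$, where $|A|\le d\le60K|A|$.
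\begin{enumerate}[(i)]
\item If $a$ is $A$-periodic and $A$ is earlier than $C$, then $|b|<|C|+1.1M|A|+1100d$.
\item If $a$ is an arc of a Tarski relator with period $A$, then $|b|<|C|+25n|A|$.
\item In both cases, if $A$ is earlier than $C$, then $|b|<K^2|C|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (i) or (ii) fails. Let $b_0$ be the initial subpath of $b$ of length $\lfloor1.1M|A|+1100d\rfloor$ or $25n|A|$ respectively. Let $b_1$ be its shift by $|C|$, which has the same label. Join the ends of $b_i$ to $a$ by paths of length at most $d$. Let $u_i$ be the path at the start of $b_i$, and let $a_i$ be the subpath of $a$ so obtained.

Both quadrilaterals have labels $\approx_{|A|}1$. Eliminate their common side, and apply Proposition \ref{p:rigid} to $a_0,a_1$. We find that $u_0\iv u_1$ is $\approx_{|A|}$ to a short path on the circle, from the start of $a_0$ to the start of $a_1$.

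The part of $b$ between the starts of $b_0$ and $b_1$ reads a cyclic shift $C'$ of $C$. So $C'$ equals $u_0\omega u_0\iv$ for a closed path $\omega$ on the circle, in the sense of $\approx_m$ with $m=\max(|A|,|C|)$. In case (i), $\omega$ is a power of a cyclic shift of $A$, and after reducing the exponent we get \eqref{e:period} for $C$. In case (ii), either $\omega$ is freely trivial, or it goes around the relator and $|C|>|A|$. Either way $C\approx_{|C|}1$. These conclusions are impossible for a period.

In case (i), statement (iii) is immediate. In case (ii), suppose $|b|\ge K^2|C|$. Then the blocks of $a$ are longer than $K^2|C|/30$, and the bridges have length at most $30K|C|$. So a subpath of $b$ of length $K^2|C|/100$ runs along one block, contrary to (i).
\end{proof}

An $A$-periodic section is \emph{taut} if no Burnside cell with period $A$ has contiguity degree $\ge\e$ to it. A section which is an arc of a Tarski relator with period $A$ is \emph{taut} if no Tarski cell with period $A$ has contiguity degree $\ge\e$ to it.

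\begin{lemma}\label{l:per}
Let $q$ be a taut $A$-periodic section, $|A|=m$. Consider a contiguity subdiagram of a cell $\pi$ to $q$, of degree at least $\e$ if $\pi$ is long and at least $0.4$ if $\pi$ is marked. Then $|b|\le(1+10\gamma)m$. The section $q$ is straight, even with $200\gamma$ in place of $\beta$.
\end{lemma}

\begin{proof}
Use induction on the number of cells. Then $b$ is straight in the contiguity subdiagram. If $\pi$ is marked, at most $m+\e^2|\pi|$ tracks join it to $b$, by (T1). By straightness at most $2\gamma|\pi|$ edges of $b$ are not on these tracks. This gives the bound.

Let $\pi$ be long, with period $B$. Then $a$ is straight too, and $|b|\ge\e|\pi|/2$. Lemma \ref{l:thin} applies outside two end segments of length $200\zeta|\pi|+1$, which is negligible compared with $\gamma|b|$.

If $\pi$ is a Tarski cell, use Lemma \ref{l:overlap}(ii) with $d=60K|B|$. If $\pi$ is a Burnside cell and $B$ is earlier than $A$, use (i) with $d=18|B|$. Both $25n|B|$ in the first case and $2M|B|$ in the second are less than $\gamma|b|$, and the bound follows. If $\pi$ is a Burnside cell and $B$ is later than $A$, exchange the roles of $a$ and $b$ and take $d=18m$. Then (i) contradicts $|a|\ge\e p|B|$.

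A subpath of $q$ of length at most $m$ is geodesic, for otherwise we would get \eqref{e:period} with a shorter $B$. So Lemma \ref{l:straight} applies with $\kappa=21\gamma$.
\end{proof}

\begin{lemma}\label{l:bridge}
Let $A$ be a period of length $m$ for which Proposition \ref{p:rigid}(a) holds, and let all earlier periods be rigid. Then every bridge for $A$ satisfies $|T|,u,u'\le Km/10$. If $b$ is an arc of a Tarski relator with period $A$, $|b|\le2Km$ and $b\approx_mt$, then $|t|\ge(1-\alpha)|b|$.
\end{lemma}

\begin{proof}
Take a minimal diagram for $T\approx_mq_1Zq_2$, where $|q_1|=u$ and $|q_2|=u'$. The path $T$ is geodesic in it, and $q_1,q_2$ are taut. Put $\eta=Jm$. Regard the boundary as a hexagon in which $q_1,q_2,T$ alternate with three paths of length at most $\eta$. Cut corners by Lemma \ref{l:cut} as long as possible. The bound $\eta$ is preserved, since in case (b) of that lemma $|\pi|\le3m$.

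At the end some vertex is within $12\eta$ of each of $q_1,q_2,T$. If no cells remain, take a median in the tree dual to the tracks. Otherwise a Greendlinger cell is not confined to one corner. Its total degree to the sections other than $T$ is at least $0.48$, so by Lemma \ref{l:per} and (T1) its perimeter is at most $10\eta$. Any of its vertices will do.

Starting at $Z$, the paths $q_1\iv$ and $q_2$ run in opposite directions on the circle of $A$. By Proposition \ref{p:rigid}(a) they can be within $24\eta$ of each other only at distance less than $10^5\eta$ from $Z$. Hence
$$|T|\ge(1-200\gamma)(u+u')-10^6\eta .$$
The minimum of \eqref{e:bridge} is at most $\eta$, so $u+u'\le10^7\eta/\alpha$. This proves the first claim.

If $b$ lies in a block, the second claim follows from Lemma \ref{l:per}. Otherwise a shorter $t$, inserted in place of $b$, would decrease \eqref{e:bridge}.
\end{proof}

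\begin{lemma}\label{l:tar}
Let $A$ be as in Lemma \ref{l:bridge}, and let $q$ be a taut section which is an arc of a Tarski relator with period $A$. Consider a contiguity subdiagram to $q$ with degree as in Lemma \ref{l:per}. Then either $|b|\le2Km$, or $\pi$ is the cell $A^p$ and the degree is less than $0.1$. The section $q$ is straight.
\end{lemma}

\begin{proof}
Argue as in Lemma \ref{l:per}. The relator involves at most $Km$ different edges of $\R$, and this settles the case of a marked cell. Let $\pi$ be long, with period $B$, and discard the negligible end segments.

If $B$ is later than $A$, then $a$ contains a $B$-periodic path longer than $K^2|B|$, contrary to Lemma \ref{l:overlap}(iii). If $B$ is earlier, then $b$ contains no block by (iii). So it consists of at most one bridge and two periodic parts. By (i) or (ii) each of these parts has length at most $m+\gamma|b|$. If $B=A$, then $\pi$ is a Burnside cell, and (ii) gives $|a|\le30nm$.

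Straightness now follows from Lemmas \ref{l:bridge} and \ref{l:straight}.
\end{proof}

\begin{lemma}\label{l:taut}
(1) Let $A$ be rigid, and let a diagram have an $A$-periodic section which is not taut. Then after changing the section by a factor $A^{\pm p}$ we get a boundary label with a cheaper diagram.

(2) Suppose all periods in Assumption \ref{a:ind} are rigid. In a minimal diagram of cost $c$, every arc of a long cell is taut in every subdiagram not containing that cell.
\end{lemma}

\begin{proof}
Take an offending contiguity subdiagram, of a cell $\pi$, with the least number of cells. The section is taut in it, so both arcs are straight. Apply Lemma \ref{l:thin}, and then Proposition \ref{p:rigid} to a middle piece. We get a short path $t_1$ from the section to $\pi$ which is $\approx_m$ to a path $t$ on their common circle.

Cut along $t_1$ and remove $\pi$. Replacing both copies of $t_1$ by $t$ costs less than $f(m)$. In (1) this gives the required diagram. In (2) it shows that the union of the two cells and $t_1$ can be replaced by a diagram of cost less than $f(m)$, contrary to minimality.
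\end{proof}

\subsection{Conjugators}

\begin{lemma}\label{l:inv}
Let two straight sections read $T$ and $T\iv$ along the boundary of a diagram. If a Greendlinger cell $\pi$ touches both, then its two arcs on them, regarded as subpaths of $T$, have fewer than $\beta|\pi|$ edges in common.
\end{lemma}

\begin{proof}
Suppose not. If $\pi$ is marked, all but $3\gamma|\pi|$ edges of each arc are joined to marked edges of $\pi$. So two marked edges of $\pi$ have the same label, contrary to (T1).

Let $\pi$ be long, with period $B$. In the middle of the common part take a subpath of length $2M|B|$ in the Burnside case and $25n|B|$ in the Tarski case. By Lemma \ref{l:thin} its two copies run close to two arcs of $\pi$. By planarity these arcs have opposite directions on $\partial\pi$. Eliminating the common subpath, we contradict Proposition \ref{p:rigid}.
\end{proof}

Now let $f(m)\le c$, and let all periods shorter than $m$ be rigid. Let $C$ be one of them and $\omega$ a closed $C$-periodic path. Suppose
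$$Z\approx_mT\iv\omega T,\qquad Z\not\approx_m1,$$
with all lengths at most $\Lambda(m)/100$. Say that $T$ is \emph{shortest} if no shorter path is $\approx_m$ to a product $QT$ with $Q$ a $C$-periodic path of length at most $p|C|$.

Assume that $T$ is shortest, and take a minimal diagram for this relation. By Lemma \ref{l:taut}(1) we may assume that $\omega$ is taut, and so straight. The two copies $T,T'$ of $T$ start on $\omega$ and are geodesic. The \emph{height} of a vertex on them is its distance from the start. Since $T$ is shortest and $Z\not\approx_m1$, we have:
\begin{enumerate}[(H1)]
\item a vertex of height $i$ is at distance at least $i$ from $\omega$;
\item vertices of heights $i$ on $T$ and $i'$ on $T'$ are at distance at least $\max(1,|i-i'|)$.
\end{enumerate}
A \emph{lower part} is a subdiagram bounded by $\omega$, initial subpaths of $T$ and $T'$, and a path called the \emph{top}. The top may be divided into at most three sections.

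\begin{lemma}\label{l:conj}
(1) A Greendlinger cell of a lower part has total degree at least $0.02$ to the top. If there are no cells, all tracks from $T$ end on the top.

(2) We have $|T|\le200|Z|$.
\end{lemma}

\begin{proof}
(1) The second statement follows from (H1) and (H2). Suppose that the first fails. The degree to $\omega$ is at most $0.51$, so the degree to $T$, say, is at least $0.23$. The upper end of the arc on $T$ is within $0.03|\pi|$ of the next contiguity arc not on the top. That arc is not on $\omega$, by (H1). It is not the arc on $T$ itself, since $T$ is geodesic. So it is on $T'$.

By (H2) the heights of the two upper ends differ by at most $0.03|\pi|$. The two lower ends are joined by gaps to each other or to $\omega$, so their heights differ by at most $2\gamma|\pi|$. This contradicts Lemma \ref{l:inv}.

(2) We show by induction on the number of cells that in a lower part with top $z$, the subpath of $T$ has length at most $200|z|$. If there are no cells, use (1). If a Greendlinger cell touches $\omega$, then the length is at most $|z|+1.01|\pi|\le60|z|$ by (H1). Otherwise apply Lemma \ref{l:cut}(a).
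\end{proof}

\subsection{The end of the induction}

\begin{proof}[Proof of Proposition \ref{p:rigid}]
Assume that all earlier periods are rigid, and write $\approx$ for $\approx_m$. A diagram of cost less than $f(m)$ has only shorter periods. So its $A$-periodic sections are taut and straight, and Lemma \ref{l:thin} applies to them with $r=3m$.

(a) By Lemma \ref{l:thin}, a path of length at most $0.06m$ joins $q'$ to a vertex of $q$ within $200d+16m$ of the start. Extend it along the circle of $A$ by at most $m/2$, so that its two ends have the same position on the circle. We get a closed path $Z$ with $|Z|\le0.6m$. Replace $A$ by the cyclic shift of $A^{\pm1}$ read along $q$ from this vertex. Using Lemma \ref{l:thin} again near the other end, and straightness, we get
\begin{equation}\label{e:AZ}
A^jZ_1\approx ZA^{\pm j'},\qquad|Z_1|\le20m,\quad j\ge M-20,\quad|j-j'|\le2\beta j+25 .
\end{equation}
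We must show that the sign is $+$ and that $Z\approx1$. The bound $2d$ then follows from straightness.

\emph{The sign $+$.} Here we use only that $j\ge0.9M$. We have $A^{-j}ZA^j\approx Z'$, where $Z'=Z_1A^{j-j'}$ and $|Z'|\le3\beta jm$. Suppose $Z\not\approx1$. By Lemma \ref{l:rep}, $Z\approx T\iv C^kT$ for a period $C$ with $|C|\le0.6m$. Then $TA^j$ conjugates $C^k$ to $Z'$. Replace both conjugators by shortest ones, and apply Lemma \ref{l:conj}(2). This gives
$$A^j\approx P_1\iv QP_2,\qquad|P_1|,|P_2|\le600\beta jm,$$
where $Q$ is $C$-periodic. Make $Q$ taut by Lemma \ref{l:taut}(1). By Lemma \ref{l:thin}, a subpath of $A^j$ of length $0.8Mm$ lies within $18|C|$ of $Q$. But Lemma \ref{l:overlap}(i) bounds its length by $0.7Mm$, a contradiction.

\emph{The sign $-$.} Put $E=ZA\iv Z\iv$. By \eqref{e:AZ} we have $EA^j\approx A^j(Z_1A\iv Z_1\iv)$. The previous case applies to this quadrilateral and gives $E\approx A^k$ with $|k|\le5$. Then $A^{kj'}\approx E^{j'}\approx A^jZ_1Z\iv$, so $|kj'-j|\le25$ and $k=1$. Thus conjugation by $Z$ inverts $A$. Since $|Z|<m$, Lemma \ref{l:rep} gives $Z^p\approx1$. As $p$ is odd, $A^2\approx1$. This contradicts straightness.

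(b) By (a) and Lemma \ref{l:tar}, both sides are straight in a minimal diagram. Away from its ends they are within $60Km$ of each other. Suppose a block of $q$ runs along a block of $q'$ for more than $10^5Km$ edges. Then by (a) they have the same direction, and a short path between them is $\approx$ to a path on the circle of $A$. Call such blocks \emph{matched}.

A block cannot be matched with two consecutive blocks. Otherwise the junction word between those would be $\approx A^j$, with $|j|\le2J$ by straightness, and would not be admissible. Hence the blocks in the middle of $q$ and $q'$ are matched one to one, and the ends of matched blocks are within $10^6Km$. So matched blocks have the same exponent $n_{x,i}$, and thus the same $x$ and $i$.

At least three consecutive blocks are matched. So we may take corresponding junction words $Z,Z'\in\mathcal Z_A$ between matched blocks. The paths between the adjacent matched blocks give $Z'\approx A^iZA^j$ with $|i|,|j|\le K^2$. Hence $Z'=Z$, and the two relators coincide.

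If $i\ne0$, then $A^{iK}Z\approx ZA^{-jK}$, and by (a) $Z$ is not admissible. So $i=0$. This says that corresponding points of the two copies of the relator are joined by a path $\approx1$. The conclusion follows.
\end{proof}

\begin{lemma}\label{l:good}
Every minimal diagram is good.
\end{lemma}

\begin{proof}
Under Assumption \ref{a:ind}, let $\Delta$ be minimal of cost $c$. Lemma \ref{l:marked} deals with the marked cells. By Lemma \ref{l:bridge}, a long relator with period of length $m$ is cyclically reduced and involves at most $Km$ different edges. Its length is $pm$ or at least $hnm/2$. This gives (T1)--(T3).

A subdiagram missing a long cell $\Pi$ costs less than $c$, and arcs of $\Pi$ are taut in it by Lemma \ref{l:taut}(2). Lemmas \ref{l:per} and \ref{l:tar} give (T4). Apply the same lemmas to the union of a cell and its contiguity subdiagram to $\Pi$. Together with \eqref{e:ab}, they give (T5) and the remaining condition.
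\end{proof}

So all the lemmas above hold without restrictions on the cost. Every equality in $\G$ is a relation $\approx_m$ for all large $m$.

\begin{lemma}[Part (2) of Theorem \ref{th:1}]
The group $\G$ is infinite and has exponent $p$.
\end{lemma}

\begin{proof}
The law $x^p=1$ holds by Lemma \ref{l:rep}. Suppose that two distinct letters $y,y'$ are equal in $\G$, with $|y|\ge|y'|$. By Lemma \ref{l:area}, the cells of a minimal diagram have perimeter at most $4|y|$. Every relator involving $y$ is longer than that. So the tracks starting on $y$ have nowhere to end. Thus the infinitely many letters are distinct in $\G$.
\end{proof}

\subsection{Subgroups}

We work in the Cayley graph of $\G$, regarded as a cover of $\R$. By Lemma \ref{l:rep}, and since $p$ is prime, every subgroup of order $p$ is conjugate to $\langle C\rangle$ for a period $C$. So it preserves a closed path labeled by $C^p$, and one of its generators shifts this path by $|C|$. Call such a path an \emph{axis} of the subgroup and of its non-trivial elements. If $O$ is an axis of $g$, then Lemma \ref{l:conj}(2) says that for every vertex $x$
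\begin{equation}\label{e:axis}
\dist(x,O)\le200\dist(x,gx).
\end{equation}

\begin{lemma}\label{l:tip}
Let $O$ be an axis of $g$, and let $z$ be a geodesic from $x$ to a vertex within $\eta$ of $gx$, where $\eta\ge10\gamma|z|$. Then $\dist(z,O)\le10^{-3}|z|+10^9\eta$.
\end{lemma}

\begin{proof}
Let $T$ be a shortest path from $O$ to $x$, and let $T'=gT$. We are in the situation of Lemma \ref{l:conj}. By (H2) and \eqref{e:axis}, vertices of $T$ and $T'$ at distance $d$ have heights at most $400d$.

Among the lower parts with top $t_1z_1t_2$, where $z_1\subset z$ and $|t_1|,|t_2|\le\eta$, take one with the least number of cells. If it has no cells, then by Lemma \ref{l:conj}(1) the top meets $O$ and we are done. Otherwise let $\pi$ be a Greendlinger cell. It touches the top. By Lemma \ref{l:cut} it is not confined to the corner $T,t_1,z_1$, nor to the corner $z_1,t_2,T'$. (In case (b) of that lemma $|\pi|\le3|z|$.) So either $\pi$ touches $\omega$, or it touches both $T\cup t_1$ and $T'\cup t_2$. If $|\pi|\le10^5\eta$, the estimate follows in both cases.

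Let $|\pi|>10^5\eta$. By Lemma \ref{l:conj}(1), $\pi$ touches $z_1$ and $|\pi|\le60|z|$. Consider only its arcs on $\omega,T,z_1,T'$. Consecutive ones are within $20\eta$ of each other.

Suppose $\pi$ touches both $T$ and $T'$. The lower ends of these two arcs have heights at most $10^4\eta$, and the heights differ by at most $2\gamma|\pi|$. By Lemma \ref{l:inv} one of the arcs has length at most $2\beta|\pi|$. Its upper end is within $20\eta$ of $z$, which gives the estimate.

Suppose $\pi$ misses $T'$, say. If it touches $\omega$, then $\dist(z,O)\le20\eta$. If not, it touches $t_2$, and it touches $T$ because its degree to $z_1$ is at most $0.51$. Then a vertex of $T$ is within $20\eta$ of the end of $t_2$ on $T'$. So that end has height at most $10^4\eta$.
\end{proof}

The next lemma completes the proof of Theorem \ref{th:1}.

\begin{lemma}[Part (3) of Theorem \ref{th:1}]
If a subgroup $\mathcal H\le\G$ contains two distinct subgroups of order $p$, then $\mathcal H=\G$.
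\end{lemma}

\begin{proof}
Choose axes $O,O'$ of two distinct subgroups of order $p$ in $\mathcal H$ so that $D=\dist(O,O')$ is as small as possible. Let $m\ge m'$ be the lengths of their periods. Let $u,v$ be the generators shifting $O,O'$ by $m,m'$.

We claim that $D\le Jm/4$. Suppose not, so that $m,m'<\gamma D$. Let $x\in O'$ be at distance $D$ from $O$, and let $z$ be a geodesic from $x$ to $ux$. Then $|z|\le2.01D$ and $\dist(ux,uvx)\le m'$. Let $O''$ be an axis of $uv$. Apply the previous lemma with $\eta=30\gamma D$ to $u$ and to $uv$. We get vertices $y,y''$ of $z$ within $0.01D$ of $O$ and $O''$ respectively.

Both ends of $z$ are at distance $D$ from $O$. So $y$ divides $z$ into parts of length at most $1.02D$. Hence $O''$ is at distance less than $0.6D$ from one of the axes $O'$, $O$, $uO'$. But $\langle uv\rangle$ is different from each of $\langle v\rangle$, $\langle u\rangle$, $u\langle v\rangle u\iv$. This contradicts the choice of $D$, and proves the claim.

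After conjugating $\mathcal H$ we may assume that $u=A$ is a period of length $m$, and that the identity lies on $O$ within $D+m$ of $O'$. Then $v$ is represented by a word of length at most $2D+3m\le Jm$. This word is admissible, since $v\notin\langle A\rangle$. By maximality of $\mathcal Z_A$, some $Z\in\mathcal Z_A$ lies in $\langle A\rangle v\langle A\rangle\subset\mathcal H$.

Let $x\in X$. If $x$ is not admissible, then $x\in\langle A\rangle$. Otherwise the word \eqref{e:tarski} is trivial in $\G$, so $x\in\langle A,Z\rangle$. Thus $\mathcal H$ contains $X$, and $\mathcal H=\G$.
\end{proof}

\end{document}
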